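\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}

\newtheorem{Theoremx}{Theorem}
\renewcommand{\theTheoremx}{\Alph{Theoremx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\fpt}{\operatorname{fpt}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}

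\begin{document}
\title[Maximal Cohen-Macaulay modules and class groups]{A sharp theorem about
maximal Cohen-Macaulay modules, and finite generation of divisor class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Polstra proved that, over a strongly $F$-regular local ring $(R,\fm)$, a single
iterate of Frobenius splits a free summand off every nonzero maximal
Cohen-Macaulay module. We show that the $e$th iterate does so as soon as
$p^e\alpha_F(R)>\dim R-\fpt(\fm)$, and that this can fail when equality holds.
In particular $p^e\geq \dim R/s(R)$ suffices, where $s(R)$ is the $F$-signature.
We also prove that every $F$-finite $F$-rational local ring has a finitely
generated divisor class group. This answers both parts of a question of Polstra
in all dimensions.
\end{abstract}

\maketitle

\section{Introduction}

Let $(R,\fm,k)$ be a Noetherian local ring of prime characteristic $p$ which is
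$F$-finite, meaning that its Frobenius endomorphism $F$ is finite. Write $F^e_*M$
for an $R$-module $M$ with scalars restricted along $F^e$. When $R$ is strongly
$F$-regular, Polstra \cite{Pol} showed that there is an $e_0$ for which
$F^{e_0}_*M$ has a free summand for every nonzero finitely generated maximal
Cohen-Macaulay module $M$. His exponent comes from Chevalley's lemma, which gives
no estimate of its size. Our first result is a sharp estimate. It is expressed
through the $F$-pure threshold $\fpt(\fm)$, the Frobenius $\alpha$-invariant
$\alpha_F(R)$, and the $F$-signature $s(R)$, whose definitions are recalled in
Section~\ref{prelims}.

\begin{Theoremx}\label{A}
Let $(R,\fm,k)$ be an $F$-finite strongly $F$-regular local ring of
characteristic $p$ and dimension $d\geq 1$. Suppose that
\[
p^e>\frac{d-\fpt(\fm)}{\alpha_F(R)}.
\]
Then for every finitely generated maximal Cohen-Macaulay module $M$ and every
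$\eta\in M\setminus\fm M$, some $R$-linear map $F^e_*M\to R$ sends $F^e_*\eta$ to
$1$. The hypothesis holds if $p^e>(d-\fpt(\fm))/s(R)$, and in particular if
$p^e\geq d/s(R)$.
\end{Theoremx}

The inequality cannot be relaxed, even if one asks only for a free summand. For
every $p$ and $e$ there is a three-dimensional hypersurface at which equality
holds and over which some $F^e_*M\neq0$ has no free summand. Nor can the bound
$(d-\fpt(\fm))/s(R)$ be multiplied by any constant less than $1$; see
Example~\ref{hypersurface}. The closest effective results we know are the ideal
containments of Luo and Polstra \cite{LP}. The inequality $\alpha_F(R)\geq s(R)$,
which yields the last sentence of Theorem~\ref{A}, is theirs.

The principal application in \cite{Pol} is that the divisor class group $\Cl(R)$
of a strongly $F$-regular local ring has finite torsion. Polstra asked whether
$\Cl(R)$ is then finitely generated, and whether it has finite rank when $R$ is
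only $F$-rational \cite[Question~1]{Pol}. Carvajal-Rojas and St\"abler
\cite{CRS} treated dimension three. Our second result gives the stronger
conclusion under the weaker hypothesis, with no restriction on the dimension or
the residue field.

\begin{Theoremx}\label{B}
The divisor class group of an $F$-finite $F$-rational local ring is finitely
generated.
\end{Theoremx}

The proofs of the two theorems are independent. That of Theorem~\ref{A} is
elementary. That of Theorem~\ref{B} uses Gabber's local uniformization theorem in
place of resolution of singularities.

\section{Preliminary results and notation}\label{prelims}

Let $(R,\fm,k)$ be an $F$-finite normal local domain of dimension $d\geq1$, with
fraction field $K$, and let $X=\Spec(R)$. Recall that $F$-finite rings are
excellent, that strongly $F$-regular rings are $F$-rational, and that $F$-finite
$F$-rational rings are normal and Cohen-Macaulay. As in \cite{Pol}, for a finitely
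generated module $M$ we put
\[
I_e(M)=\{\eta\in M\mid \varphi(F^e_*\eta)\in\fm
\text{ for all }\varphi\in\Hom_R(F^e_*M,R)\},\qquad I_e=I_e(R).
\]
Suppose that $R$ is strongly $F$-regular. Let $a_e$ be the largest rank of a free
summand of $F^e_*R$ and, with a bar denoting integral closure, let
\[
\nu_e=\max\{n\mid \fm^n\not\subseteq I_e\},\qquad
m_e=\max\{n\mid I_e\subseteq\overline{\fm^n}\}.
\]
The invariants in Theorem~\ref{A} are the limits
\[
s(R)=\lim_{e\to\infty}\frac{a_e}{\operatorname{rank}F^e_*R},\qquad
\fpt(\fm)=\lim_{e\to\infty}\frac{\nu_e}{p^e},\qquad
\alpha_F(R)=\lim_{e\to\infty}\frac{m_e}{p^e};
\]
see \cite{Tuc}, \cite{TW}, and \cite{Pan,TY} respectively, or
\cite[Section~2.2]{LP}. One has $s(R)>0$ by \cite{AL}.

For any $R$ as above, let $R^\star$ be the completion of its strict
henselization. This ring is $F$-finite and has separably closed residue field.
The map $R\to R^\star$ is faithfully flat with geometrically regular fibers,
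$\fm R^\star$ is the maximal ideal, and $F^e_*$ commutes with $-\otimes_RR^\star$
on finitely generated modules. Hence $I_e(M\otimes R^\star)=I_e(M)\otimes R^\star$,
and passing to $R^\star$ preserves strong $F$-regularity and the three invariants.
It also preserves $F$-rationality \cite[Theorem~3.1]{Vel}. The map
$\Cl(R)\to\Cl(R^\star)$ is injective, because freeness of a finitely generated
module descends.

The inequality $\alpha_F(R)\geq s(R)$ below is \cite[Corollary~4.7]{LP}. We
include a proof for completeness.

\begin{lemma}\label{alpha}
If $R$ is strongly $F$-regular, then $\fpt(\fm)\geq\alpha_F(R)\geq s(R)$.
\end{lemma}

\begin{proof}
From $\fm^{\nu_e+1}\subseteq I_e\subseteq\overline{\fm^{m_e}}$ we get
$\nu_e+1\geq m_e$, which gives the first inequality.

Let $0\neq g\in I_e$, and let $V$ be a discrete valuation ring between $R$ and
$K$, with valuation $v$. For $f\geq e$ put $S=R^{1/p^f}$ and $x=g^{1/p^e}\in S$,
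and choose an $R$-linear surjection $\pi\colon S\to R^{\oplus a_f}$. Since
$g\in I_e$, we have $\pi(xS)\subseteq\fm R^{\oplus a_f}$. The $V$-span $\Lambda$
of $S$ in $K^{1/p^f}$ is free of rank $r=\operatorname{rank}F^f_*R$, and $\pi$
induces a surjection $\Lambda/x\Lambda\to(V/\fm V)^{\oplus a_f}$. Therefore
\[
r\,v(g)=\ell_V(\Lambda/g\Lambda)=p^e\,\ell_V(\Lambda/x\Lambda)
\geq p^ea_f\,v(\fm).
\]
Letting $f\to\infty$ gives $v(g)\geq p^es(R)v(\fm)$. By the valuative criterion
for integral closure, $m_e\geq\lfloor p^es(R)\rfloor$.
\end{proof}

The rest of this section prepares for Theorem~\ref{B}. Beyond normality,
$F$-rationality will enter only through the next lemma.

\begin{lemma}\label{stable}
Suppose that $R$ is $F$-rational and that $U\subseteq X$ is open with complement
of codimension at least $2$. Then $H^1(U,\cO_U)$ has no nonzero finitely generated
submodule stable under Frobenius. In particular, Frobenius acts injectively on
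$H^1(U,\cO_U)$.
\end{lemma}

\begin{proof}
Write $U=X\setminus V(\fa)$, so that $H^1(U,\cO_U)=H^2_\fa(R)$, and suppose that
$N\neq0$ is such a submodule. After localizing at a minimal prime of its support,
we may assume that $N$ has finite length. As $H^0_\fa(R)=H^1_\fa(R)=0$, we have
$N\subseteq H^0_\fm(H^2_\fa(R))=H^2_\fm(R)$, compatibly with Frobenius. Since $R$
is Cohen-Macaulay, $d=2$. But then $H^2_\fm(R)$ has infinite length and has no
proper nonzero Frobenius stable submodule \cite[Theorem~2.6]{Smi}, a
contradiction. Finally, an element killed by Frobenius generates a stable
submodule, so it is zero.
\end{proof}

Vanishing theorems of the following kind are due to Lodh \cite{Lod} and to Ishii
and Yoshida \cite{IY}, who cover in particular the case of a regular base. We give
a direct argument for the form we need.

\begin{lemma}\label{vanishing}
Suppose that $R$ is $F$-rational and that $Y\to X$ is projective and birational,
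with $Y$ integral and normal. Then $H^1(Y,\cO_Y)=0$.
\end{lemma}

\begin{proof}
The morphism is an isomorphism over an open set $U\subseteq X$ whose complement
has codimension at least $2$. The image of $H^1(Y,\cO_Y)\to H^1(U,\cO_U)$ is
finitely generated and stable under Frobenius, so it is zero by
Lemma~\ref{stable}. Thus any \v Cech $1$-cocycle of $\cO_Y$ on a finite affine
cover $\{Y_i\}$ has the form $h_i-h_j$ with $h_i\in\cO(Y_i\cap U)$. We show that
$h_i\in\cO(Y_i)$.

The sheaves $\cO_{Y_i}+\cO_{Y_i}h_i$ glue to a fractional ideal sheaf on $Y$. On
its normalized blowup $Y'$ it generates $\cO_{Y'}(E)$, where $E$ is an effective
Cartier divisor disjoint from $U$. The $h_i$ glue to a global generator of
$\cO_{Y'}(E)/\cO_{Y'}=\cO_E(E)$. Hence $E$ has degree $0$ on the curves of the
closed fiber that lie in $E$. It has nonnegative degree on the other curves, so it
is nef.

Choose an effective Cartier divisor $H$ on $Y'$ with $-H$ ample, as we may because
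$Y'\to X$ is projective and birational. For each $n\geq0$ the divisor $nE-H$ is
ample on the closed fiber, hence ample on $Y'$. So $\cO_{Y'}(t(nE-H))$ is globally
generated for some $t>0$. Its global sections lie in $H^0(U,\cO_U)=R$, and
therefore $nE\leq H$. As $n$ is arbitrary, $E=0$. Thus $h_i$ is regular on the
preimage of $Y_i$, and so on $Y_i$ by normality.
\end{proof}

We use the following facts about a projective scheme $T$ over a field $k$
\cite[Expos\'e~XII, and Expos\'e~XIII, 4.6, 4.7, 5.1]{SGA6}. Its fppf Picard
functor is represented by a group scheme $P$, locally of finite type over $k$,
with Lie algebra $H^1(T,\cO_T)$ and with $\Pic(T)\subseteq P(k)$. The numerically
trivial classes form an open subgroup $P^\tau$ of finite type, and
$P(\bar k)/P^\tau(\bar k)$ is finitely generated. The use of Picard schemes of
infinitesimal fibers to study local class groups is classical; compare
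\cite{Lip,Bou}.

\begin{lemma}\label{picard}
Suppose that $R$ is complete, and let $Y$ be a projective $R$-scheme with
$H^1(Y,\cO_Y)=0$. Then $\Pic(Y)$ is finitely generated.
\end{lemma}

\begin{proof}
Let $\cI=\fm\cO_Y$, and let $Y_n$ be the subscheme defined by $\cI^n$. A
coefficient field makes $Y_n$ a projective $k$-scheme. Put
$N^j_n=\ker(H^j(\cI^n)\to H^j(\cO_Y))$. By \cite[3.3.2]{EGA},
$\bigoplus_nH^j(\cI^n)$ is a finitely generated module over $\bigoplus_n\fm^n$.
So there is a $c$ such that its submodule $\bigoplus_nN^j_n$ is generated in
degrees at most $c$, for $j=1,2$. For $r\in\fm^n$, the multiplication map
$r\colon\cI^i\to\cI^n$ factors through the inclusion $\cI^i\subseteq\cO_Y$. It
follows that $N^j_{n+c}\to H^j(\cI^n)$ is zero for all $n\geq0$.

We claim that the following maps are zero for $n>2c$:
\begin{align}
H^1(\cO_{Y_{n+c}})&\longrightarrow H^1(\cO_{Y_n}),\label{lie}\\
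H^1(\cI^n/\cI^{2n})&\longrightarrow H^1(\cI^{n-c}/\cI^{n+1}).\label{kernel}
\end{align}
A class in the source of \eqref{lie} has its coboundary in $N^2_{n+c}$, so its
image lifts to $H^1(\cO_Y)=0$. A class in the source of \eqref{kernel} has its
coboundary in $N^2_{2n}$, so its image in $H^1(\cI^n/\cI^{n+1})$ lifts to
$H^1(\cI^n)=N^1_n$. This group maps to zero in $H^1(\cI^{n-c})$, which proves the
claim.

Let $n>2c$ and let $B$ be a $k$-algebra. The ideals $\cI^n/\cI^{2n}$ and
$\cI^{n-c}/\cI^{n+1}$ have square zero, so $x\mapsto1+x$ embeds them in the
sheaves of units. A line bundle on $Y_{2n}\otimes_kB$ that is trivial on
$Y_n\otimes_kB$ therefore comes from $H^1(\cI^n/\cI^{2n})\otimes_kB$. By
\eqref{kernel} we obtain:
\begin{itemize}
\item[$(*)$] a line bundle on $Y_{2n}\otimes_kB$ that is trivial on
$Y_n\otimes_kB$ is trivial on $Y_{n+1}\otimes_kB$.
\end{itemize}
In particular, a line bundle on $Y$ that is trivial on $Y_n$ is trivial on every
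$Y_{n'}$. By the theorem on formal functions it then has a section vanishing
nowhere on $Y_1$, so it is trivial. Thus $\Pic(Y)\to\Pic(Y_n)$ is injective.

Let $P_n$ be the Picard scheme of $Y_n$. We work in the abelian category of
commutative group schemes of finite type over $k$. The images of
$P^\tau_{n'}\to P^\tau_n$ stabilize for $n'\gg0$ to a closed subgroup scheme
$G_n$, and the maps $G_{n+1}\to G_n$ are epimorphisms. For $n>2c$, the kernel of
$G_{n+1}\to G_n$ is the image of the kernel of $G_{2n}\to G_n$, and this image is
zero by $(*)$. Hence $G_{n+c}\to G_n$ is an isomorphism. By \eqref{lie} it is zero
on Lie algebras, so $G_n$ is finite.

The line bundles on $Y$ that are numerically trivial on $Y_1$ are numerically
trivial on every $Y_{n'}$. They therefore form a subgroup of the finite group
$G_n(k)$. The quotient of $\Pic(Y)$ by this subgroup embeds in the finitely
generated group $P_1(\bar k)/P_1^\tau(\bar k)$.
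\end{proof}

Finally, we record the two results of Gabber that we need.

\begin{theorem}[Gabber]\label{gabber}
Let $X$ be the spectrum of an excellent local domain.
\begin{enumerate}
\item There are an integral scheme $Z$, a proper surjective generically finite
morphism $Z\to X$, and a finite open cover $\{V_i\}$ of $Z$, such that each
$V_i\to X$ is a composite of dominant morphisms $V_i\to X_i\to X$ with $X_i$
integral, regular, and of finite type over $X$.
\item If $X$ is strictly henselian, $U\subseteq X$ is open, and $\ell$ is a prime
invertible on $X$, then the \'etale cohomology group $H^1(U,\mathbb Z/\ell)$ is
finite.
\end{enumerate}
\end{theorem}

Part (1) is weak local uniformization \cite[Expos\'e~VII, Th\'eor\`eme~1.1]{ILO},
combined with the standard form of coverings in the alteration topology
\cite[Expos\'e~II, \S3]{ILO}. Part (2) is the constructibility theorem
\cite[Introduction, Th\'eor\`eme~1]{ILO} for $U\to X$, read at the closed point.

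\section{Main results}

\begin{theorem}\label{main}
Let $(R,\fm,k)$ be an $F$-finite strongly $F$-regular local ring of
characteristic $p$ and dimension $d\geq1$, and suppose that
$p^e\alpha_F(R)+\fpt(\fm)>d$. Then
\[
I_e(M)\subseteq JM
\]
for every finitely generated maximal Cohen-Macaulay module $M$ and every reduction
$J$ of $\fm$.
\end{theorem}

The first step of the proof, mapping $M$ to the canonical module, follows the idea
of \cite[Theorem~3.1]{Pol}. In place of Chevalley's lemma, we then compare the
splittings of $R$ with those of a Noether normalization.

\begin{proof}
We may replace $R$ by $R^\star$. Then $k$ is infinite, so after shrinking $J$ we
may assume that $J=(x_1,\ldots,x_d)$. Let $A=k[[x_1,\ldots,x_d]]\subseteq R$, with
maximal ideal $\fn$ and fraction field $L$. Suppose that there is an element
$\eta\in I_e(M)\setminus JM$.

The module $M$ is free over $A$ and $\eta\notin\fn M$. So there is an $A$-linear
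map $\lambda\colon M\to A$ with $\lambda(\eta)=1$. Extend $r\mapsto\lambda(r\eta)$
to an $L$-linear map $w\colon K\to L$, and note that $w(1)=1$. As $w$ spans
$\Hom_L(K,L)$ over $K$, the fractional ideal
\[
W=\{b\in K\mid w(bR)\subseteq A\}
\]
is isomorphic to $\Hom_A(R,A)$. The rule $\lambda(r\xi)=w(r\theta(\xi))$, for
$r\in R$ and $\xi\in M$, defines an $R$-linear map $\theta\colon M\to W$ with
$\theta(\eta)=1$. Fix $0\neq c\in A$ with $cW\subseteq R$. By Rees's theorem
\cite[Theorem~9.1.2]{HS} we can also fix $h$ such that
$\overline{\fm^n}=\overline{J^n}\subseteq J^{n-h}$ for all $n\geq h$.

Let $Q=p^f$ be large. Choose $y\in\fm^{\nu_f}\setminus I_f$ and
$\varphi\in\Hom_R(F^f_*R,R)$ sending $F^f_*y$ to $1$. Let $\Phi$ be a generator of
$\Hom_A(F^f_*A,A)$, which is free of rank one over $F^f_*A$. We extend $\varphi$
to $K$ and $\Phi$ to $L$, and omit $F^f_*$ from their arguments. Both
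$w\circ\varphi$ and $\Phi\circ w\neq0$ belong to $\Hom_L(F^f_*K,L)$, which has
dimension one over $F^f_*K$. Hence there is a $g\in K$ with
\begin{equation}\label{compare}
w(\varphi(z))=\Phi(w(gz))\qquad\text{for all }z\in K.
\end{equation}

We claim that $gb^Q\in W$ for all $b\in W$. For $a\in A$ and $r\in R$,
equation~\eqref{compare} gives
\[
\Phi\bigl(a\,w(gb^Qr)\bigr)=w\bigl(\varphi(b^Qar)\bigr)
=w\bigl(b\,\varphi(ar)\bigr)\in A.
\]
Because $\Phi$ is a generator, any $\beta\in L$ with $\Phi(A\beta)\subseteq A$
lies in $A$. Thus $w(gb^Qr)\in A$, as claimed. In particular $g\in W$.

By the claim, $\xi\mapsto cg\,\theta(\xi)^Q$ is an $R$-linear map
$F^e_*M\to F^{e+f}_*R$. It sends $\eta$ to $cg$, so
$cg\in I_{e+f}\subseteq\overline{\fm^{m_{e+f}}}$. Consequently
$cgy\in J^{m_{e+f}+\nu_f-h}$, and applying $w$ yields
\[
c\,w(gy)\in\fn^{m_{e+f}+\nu_f-h}.
\]
On the other hand, $w(gy)\in A$ and $\Phi(w(gy))=w(1)=1$ by \eqref{compare}. So
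$w(gy)$ does not lie in $\fn^{[Q]}$, an ideal containing $\fn^{d(Q-1)+1}$. Since
the $\fn$-adic order is a valuation on $A$, we conclude that
\[
m_{e+f}+\nu_f-h\leq\ord_\fn(c)+d(Q-1).
\]
Neither $c$ nor $h$ depends on $f$. Dividing by $Q$ and letting $f\to\infty$ gives
$p^e\alpha_F(R)+\fpt(\fm)\leq d$, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Take $J=\fm$ in Theorem~\ref{main}. The last sentence follows from
Lemma~\ref{alpha}, which gives $\alpha_F(R)\geq s(R)$ and $\fpt(\fm)>0$.
\end{proof}

In particular $e=1$ suffices whenever $p\geq d/s(R)$. The $F$-signatures of the
general reductions modulo $p$ of a complex singularity of klt type are bounded
away from zero \cite{AA,LP}. For these reductions, therefore, a single Frobenius
pushforward suffices once $p\gg0$.

We turn to sharpness. In both examples $k$ is a perfect field and $q=p^e$ is
arbitrary. We use two standard facts about a power series ring $(S,\fn)$ over $k$,
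with $Q=p^f$. If a subring $R\subseteq S$ is an $R$-module summand of $S$, then
$I_f\subseteq R\cap\fn^{[Q]}$. If $R=S/(g)$, then $I_f=(\fn^{[Q]}:g^{Q-1})/(g)$ by
Fedder's lemma \cite{Fed}.

\begin{example}\label{hypersurface}
For $r\geq1$ let $h=z_1w_1+\cdots+z_rw_r$, and put
\[
R_r=k[[x,y,\underline z,\underline w]]/(xy-h^q),\qquad
B_r=k[[u,v,\underline z,\underline w]]/(uv-h).
\]
Setting $x=u^q$ and $y=v^q$ identifies $R_r$ with the degree zero part of $B_r$
for the $\mathbb Z/q$-grading in which $u$ and $v$ have degrees $1$ and $-1$ and
the other variables have degree $0$. So $R_r$ is a summand of the quadric $B_r$,
and is strongly $F$-regular of dimension $d=2r+1$. Fedder's lemma gives
$(\prod z_iw_i)^{Q-1}\notin I_f$, whence $d-\fpt(\fm)\leq1$. It also gives
$x,y,z_i^q,w_i^q\in I_e$.

The Koszul matrix factorization of $xy-\sum z_i^qw_i^q$ has entries
$0,\pm x,\pm y,\pm z_i^q,\pm w_i^q$. Let $M\subseteq R_r^{\oplus n}$ be the image
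of one of its two matrices, and let $C$ be the cokernel. Both modules are nonzero
and maximal Cohen-Macaulay, and $M\subseteq I_e^{\oplus n}$. As $R_r$ is
Gorenstein, $\Ext^1(F^e_*C,R_r)=0$. Every map $F^e_*M\to R_r$ therefore extends to
$F^e_*R_r^{\oplus n}$, and so has image in $\fm$. Thus \emph{$F^e_*M$ has no free
summand}.

(a) The ring $R_1=k[[(t_1t_2)^q,(t_3t_4)^q,t_1t_4,t_2t_3]]$ is a summand of
$k[[t_1,\ldots,t_4]]$. A monomial of $R_1$ divisible by some $t_i^Q$ is a product
of at least $Q/q$ of the four generators. Hence $\alpha_F(R_1)\geq1/q$, and
$q\,\alpha_F(R_1)\geq d-\fpt(\fm)$. By Theorem~\ref{A} equality must hold. So the
strict inequality in that theorem is necessary.

(b) We show that $s(B_r)\to1$, using the tensor product method of \cite{HM}. By
Fedder's lemma, $s(S/(g))$ is the limiting proportion of the dimension of
$S/\fn^{[Q]}$ taken up by free $k[T]/(T^Q)$-summands, where $T$ acts as $g$. A sum
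of power series in disjoint sets of variables corresponds to a tensor product of
modules over this Hopf algebra, and the tensor product of a free module with any
module is free. Therefore
\[
1-s(B_r)\leq(1-s(B_1))^{\lfloor(r+1)/2\rfloor}\longrightarrow0.
\]
Now $B_r$ has rank $q$ over $R_r$, and each free $B_r$-summand of $F^f_*B_r$
contributes a free $R_r$-summand. So $q\,s(R_r)\geq s(B_r)$ by
\cite[Theorem~4.11]{Tuc}. Given $0<\varepsilon<1$, it follows that
$q>(1-\varepsilon)(d-\fpt(\fm))/s(R_r)$ for $r\gg0$, although $F^e_*M$ has no free
summand.
\end{example}

The bound is also attained with $\alpha_F(R)=1$ and $d-\fpt(\fm)$ arbitrarily
large.

\begin{example}
Let $n=q+1$, and let $R=k[[a_ib_j]]\subseteq k[[a_1,\ldots,a_n,b_1,\ldots,b_n]]$
be the completed Segre product, of dimension $d=2n-1$. Then $I_f\subseteq\fm^Q$ and
$(\prod a_ib_i)^{Q-1}\notin I_f$. So $\alpha_F(R)\geq1$ and $d-\fpt(\fm)\leq q$.
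Let $M_j$ be the $R$-module generated by the monomials of degree $j$ in the $a_i$.
It is maximal Cohen-Macaulay for $j<n$, by the K\"unneth formula
\cite[Theorem~4.1.5]{GW}. The module $M_1$ has rank one and is not free, so every
map $M_1\to R$ has image in $\fm$. The $q$th power map $M_1\to F^e_*M_q$ then
shows that the minimal generator $a_1^q$ of $M_q$ lies in $I_e(M_q)$. By
Theorem~\ref{A} we must have $\alpha_F(R)=1$ and $d-\fpt(\fm)=q$.
\end{example}

We now come to class groups. For strongly $F$-regular rings, Polstra's finiteness
theorem for the torsion subgroup extended work of Carvajal-Rojas \cite{CR}, and
Martin \cite{Mar} later bounded the order of this subgroup by $1/s(R)$. These
results do not control the rank. The finiteness theorems for rational
singularities in dimension two \cite{Lip}, over $\mathbb C$ \cite{Kaw}, and in
dimension three \cite{CRS} all concern settings in which resolutions exist. The
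useful feature of a resolution is that every divisor class comes from a line
bundle on it. The next proposition shows that a normal birational model with
nearly this property always exists.

\begin{proposition}\label{model}
Let $R$ be an excellent normal local domain. There are a projective birational
morphism $\pi\colon Y\to X=\Spec(R)$ with $Y$ integral and normal, an integer
$N\geq1$, and a subgroup $\Gamma\subseteq\Cl(R)$, such that $\Cl(R)/\Gamma$ is
finitely generated and $N\Gamma\subseteq\pi_*\Pic(Y)$.
\end{proposition}

\begin{proof}
Take $Z$, $V_i$, and $X_i$ as in Theorem~\ref{gabber}(1), and let $N$ be the
generic degree of $Z\to X$. By flattening \cite[Th\'eor\`eme~5.2.2]{RG}, there is
a blowup of $X$ over which the strict transform of $Z$ is flat, and hence finite.
Normalize both schemes and pull back the cover $\{V_i\}$. We may thus assume that
$Z$ is normal and that $Z\to X$ factors through a finite surjection
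$\rho\colon Z\to Y$, where $Y$ is normal and $\pi\colon Y\to X$ is projective and
birational.

Let $U$ be the regular locus of $X$, and let $D$ be a Weil divisor on $X$. Pull
the Cartier divisor $D|_U$ back to the preimage of $U$ in $X_i$, and take its
closure in $X_i$. The result is Cartier because $X_i$ is regular. Let $D_i$ be its
pullback to $V_i$. The assignment $D\mapsto D_i$ is additive, and over $U$ each
$D_i$ is the pullback of $D|_U$. So $D_i-D_j$ is a divisor on the normal scheme
$V_i\cap V_j$ supported over $X\setminus U$. Only finitely many prime divisors of
$Z$ lie over $X\setminus U$. Hence the homomorphism
\[
\delta\colon D\longmapsto(D_i-D_j)_{i,j}
\]
has finitely generated image. Let $\Gamma$ be the image of $\ker\delta$ in
$\Cl(R)$. Then $\Cl(R)/\Gamma$ is finitely generated.

If $\delta(D)=0$, the $D_i$ glue to a Cartier divisor $D_Z$ on $Z$. For each
$y\in Y$ this divisor is principal on the semilocal scheme
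$Z\times_Y\Spec(\cO_{Y,y})$, and the norm of an equation for it is an equation for
$\rho_*D_Z$ at $y$. Thus $\rho_*D_Z$ is Cartier. The norm of an element of $K$ is
its $N$th power, so $\pi_*\rho_*D_Z=ND$.
\end{proof}

Since $p$ may divide $N$, we must also control the $p$-torsion of $\Cl(R)$. We do
so with logarithmic differentials, a technique that goes back to Cartier and to
Samuel \cite{Sam}. For an $\mathbb F_p$-algebra $S$, let $\Omega_S$ be the module
of differentials over $\mathbb F_p$. The inverse Cartier operator is the additive
map $C^{-1}\colon\Omega_S\to\Omega_S/\dd S$ given by
$C^{-1}(a\,\dd b)=a^pb^{p-1}\dd b$. If $S$ is a field, then $\ker(\dd)=S^p$ and
$\ker(1-C^{-1})=\dlog S^\times$ \cite[Theorem~9.2.2]{GS}.

The last equality also holds when $S$ is an $F$-finite regular local ring. Indeed,
$\Omega_S$ is free, so by the case of a field an element of the kernel is
$\dlog(u\prod\pi_j^{n_j})$, with $u$ a unit and the $\pi_j$ pairwise nonassociate
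primes. Each $\dlog\pi_j$ has a pole along $\pi_j$, because the residue field at
$(\pi_j)$ is separable over $\mathbb F_p$. So $p$ divides every $n_j$, and the
element equals $\dlog u$.

\begin{proposition}\label{torsion}
Let $R$ be a complete $F$-finite $F$-rational local ring with separably closed
residue field. Then the $N$-torsion subgroup $\Cl(R)[N]$ is finite for every
$N\geq1$.
\end{proposition}

\begin{proof}
It suffices to treat a prime $N$. Let $U$ be the regular locus, so that
$\Cl(R)=\Pic(U)$. If $N\neq p$, the Kummer sequence makes $\Pic(U)[N]$ a quotient
of $H^1(U,\mathbb Z/N)$, which is finite by Theorem~\ref{gabber}(2). Now let
$N=p$.

Let $G$ be the group of $g\in K^\times$ whose divisor is $p$ times a Weil divisor.
Then $\Cl(R)[p]\cong G/R^\times K^{\times p}$. The module
$\Omega'=H^0(U,\Omega_U)\subseteq\Omega_K$ is the reflexive hull of $\Omega_R$, so
it is finitely generated. It contains $\dlog G$, since locally on $U$ each
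$g\in G$ is a unit times a $p$th power. Choose $g_1,\ldots,g_n\in G$ such that the
$\dlog g_i$ generate the $R$-span of $\dlog G$. We will show that the $g_i$
generate $G/R^\times K^{\times p}$.

We first claim that
\begin{equation}\label{exact}
\Omega'\cap\dd K=\dd R.
\end{equation}
Each local ring $\cO$ of $U$ has a $p$-basis \cite{KN}. So $\Omega_\cO/\dd\cO$ is
free over $\cO^p$, and therefore $\Omega_\cO\cap\dd K=\dd\cO$. Thus
$\Omega'\cap\dd K=H^0(U,\dd\cO_U)$. The claim now follows from the exact sequence
$0\to\cO_U\xrightarrow{F}\cO_U\to\dd\cO_U\to0$, because Frobenius is injective on
$H^1(U,\cO_U)$ by Lemma~\ref{stable}.

Write $R$ as a quotient of a power series ring $S$ over $k$, and denote images in
$R$ or $\Omega'$ by a bar. Let $T=\Omega_S\oplus S^{\oplus n}$, regard $\dd S$ as
a subgroup of the first summand, and define
\begin{align*}
\epsilon&\colon T\to\Omega', &
\epsilon(\omega,a_1,\ldots,a_n)&=\bar\omega+\textstyle\sum\bar a_i\dlog g_i,\\
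\gamma&\colon T\to T/\dd S, &
\gamma(\omega,a_1,\ldots,a_n)&=(C^{-1}\omega,a_1^p,\ldots,a_n^p).
\end{align*}
The induced map $\epsilon'\colon T/\dd S\to\Omega_K/\dd K$ satisfies
$\epsilon'\gamma=C^{-1}\epsilon$. Let $E=\ker\epsilon$. By \eqref{exact}, the
kernel of $\epsilon'$ is the image $E'$ of $E$ in $T/\dd S$. In particular
$\gamma(E)\subseteq E'$.

Next we show that $1-\gamma\colon E\to E'$ is onto. Let $\kappa_1,\ldots,\kappa_r$
generate the $S$-module $E$, and write $\gamma(\kappa_j)=\sum_ib_{ij}\kappa_i$ in
$E'$, with $b_{ij}\in S$. For $t_1,\ldots,t_r\in S$ we have
\[
(1-\gamma)\Bigl(\sum_it_i\kappa_i\Bigr)
=\sum_i\Bigl(t_i-\sum_jb_{ij}t_j^p\Bigr)\kappa_i.
\]
The endomorphism $(t_i)\mapsto(t_i-\sum_jb_{ij}t_j^p)$ of $\mathbb G_{a,S}^r$ is
\'etale. On the closed fiber its image is an open subgroup of a connected group,
so it is surjective there. As $S$ is strictly henselian, it is surjective on
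$S$-points, as required.

Now let $g\in G$, and choose $\tau\in T$ with $\epsilon(\tau)=\dlog g$. Then
$(1-\gamma)\tau\in\ker\epsilon'=E'$. After changing $\tau$ by an element of $E$,
we may assume that $(1-\gamma)\tau=0$. Write $\tau=(\omega,a_1,\ldots,a_n)$. Then
each $a_i$ lies in $\mathbb F_p$, and $\omega=\dlog u$ for some $u\in S^\times$.
Lifting the $a_i$ to integers, we get $\dlog g=\dlog(\bar u\prod g_i^{a_i})$.
Hence $g\in\bar u\prod g_i^{a_i}\cdot K^{\times p}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Since $\Cl(R)$ embeds in $\Cl(R^\star)$, we may assume that $R$ is complete with
separably closed residue field. Take $Y$, $N$, and $\Gamma$ as in
Proposition~\ref{model}. By Lemmas~\ref{vanishing} and~\ref{picard}, $\Pic(Y)$ is
finitely generated, and hence so is $N\Gamma$. The kernel of multiplication by $N$
on $\Gamma$ is finite by Proposition~\ref{torsion}. Thus $\Gamma$ is finitely
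generated. Since $\Cl(R)/\Gamma$ is finitely generated, so is $\Cl(R)$.
\end{proof}

The first assertion below extends the finiteness of torsion in \cite{Pol} from
strongly $F$-regular rings to $F$-rational rings.

\begin{corollary}
Let $R$ be an $F$-finite $F$-rational local ring. Then the torsion subgroup of
$\Cl(R)$ is finite, and the factorial and $\mathbb Q$-factorial loci of $\Spec(R)$
are open.
\end{corollary}

\begin{proof}
The first assertion is immediate from Theorem~\ref{B}. Let $D_1,\ldots,D_t$
generate $\Cl(R)$. They also generate the class group of every localization of
$R$. The two loci are therefore the sets on which all the $D_i$ are Cartier,
respectively $\mathbb Q$-Cartier, and these are finite intersections of open sets.
\end{proof}

Unlike Theorem~\ref{A}, Theorem~\ref{B} is not effective, because we have no
control over the alteration in Theorem~\ref{gabber}. Martin's bound for the
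torsion subgroup suggests the following problem.

\begin{question}
Let $R$ be an $F$-finite strongly $F$-regular local ring. Is the rank of $\Cl(R)$
bounded in terms of $\dim R$ and a positive lower bound for $s(R)$?
\end{question}

\end{document}
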